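\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{running}{Running Example}

\newcommand{\mso}{\textsc{mso}\xspace}
\newcommand{\bc}{\textsc{bc}\xspace}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\win}{\mathsf{win}}
\newcommand{\num}{\mathsf{num}}

\title{Second-Order Arithmetic over Borel Sets of Branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\part{Introduction}
This part states the two main theorems (Section~\ref{sec:intro}) and fixes
notation (Section~\ref{sec:prelim}).

\section{Introduction}\label{sec:intro}

Decidability proofs for monadic second-order logic (\mso) follow a common
pattern: a formula is evaluated compositionally in a finite algebra, and this
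algebra is shown to have a finite description. Boja\'nczyk~\cite{Boj15} uses
monads to isolate the generic part of the pattern. He also records where it
stops. It covers countable chains, but it cannot cover chains of size
continuum, because the \mso theory of the real line is
undecidable~\cite{She75,GS82}. The undecidability proof builds its sets by
transfinite induction, so one can hope that the pattern resumes once all sets
are Borel. Shelah conjectured that this restriction restores decidability, both
for the line and for the tree $2^{\le\omega}$ of finite and infinite bit
sequences \cite[Conjectures 7B and 7A]{She75}.

This paper measures the actual strength of the tree, which turns out to be that
of second-order arithmetic. Two examples show where the strength comes from.

\begin{example}\label{ex:gdelta}
Every $G_\delta$ set of branches has the form ``the branch visits $N$
infinitely often'', for some set of nodes $N$. Indeed, write the set as a
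decreasing intersection of open sets $U_n$. For each $n$, put into $N$ the
minimal nodes of length at least $n$ all of whose branches lie in $U_n$.
It follows that quantification over $F_\sigma$ sets can be simulated using sets
of nodes, and is decidable by Rabin's theorem~\cite{Rab69}. The same goes for
Boolean combinations of $m$ such sets, if $m$ is fixed. If $m$ is not fixed,
then a set of branches carries a number, namely the least $m$ that it needs.
\end{example}

\begin{running}
Fix $A\subseteq\omega$, and let $X$ be the set of nodes of the countably
branching tree whose depth is in $A$. Consider three possibilities for the
lengths of the successive maximal intervals of $A$:
\[
 n,n,n,n,\ldots \qquad\quad n,m,n,m,\ldots\ (n\neq m) \qquad\quad 1,2,3,4,\ldots
\]
We will construct one formula, independent of $n$ and $m$, which accepts $X$ in
the first case and rejects it in the second. It has a single quantifier over
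sets of branches. In the third case it is true if this quantifier ranges over
Borel sets, and false if it ranges over Boolean combinations of $F_\sigma$ sets.
\end{running}

By \emph{second-order arithmetic} we mean the set of true sentences about the
natural numbers with addition, multiplication and quantification over all sets
of numbers. All proofs are in \textsc{zfc}.

\begin{theorem}\label{thm:bc}
The \mso theory of $2^{\le\omega}$, with quantification over Boolean
combinations of $F_\sigma$ sets, is computably isomorphic to second-order
arithmetic.
\end{theorem}

Thus closing Rabin's decidable case under Boolean operations already gives the
largest complexity that is possible for sets coded by reals in the usual way.
For all Borel sets we prove the following.

\begin{theorem}\label{thm:borel}
From a sentence $\varphi$ in the language of second-order arithmetic one can
compute an \mso sentence which is true in $2^{\le\omega}$, with quantification
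over Borel sets, if and only if $\varphi$ is true after adding a Laver real.
Consequently:
\begin{enumerate}
\item the Borel theory of $2^{\le\omega}$ is both $\Sigma^1_2$-hard and
  $\Pi^1_2$-hard;
\item if every real is constructible, or if projective determinacy holds, then
  this theory is computably isomorphic to second-order arithmetic;
\item some sentence belongs to this theory in the constructible universe $L$,
  but not in a forcing extension of $L$.
\end{enumerate}
\end{theorem}

In particular, Conjecture 7A fails, and the theory that it speaks about depends
on the ambient model of set theory. We do not know if item 2 holds without any
hypothesis.

\paragraph*{Earlier work.}
Manthe~\cite{Man24} proved Conjecture 7B. He also showed that on the line, the
Boolean combinations of $F_\sigma$ sets form an elementary substructure of the
Borel sets. On the tree the two theories will turn out to be different.
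Conjecture 7A appears as an open problem in~\cite{Gur85}, and in the work of
Boja\'nczyk, Casares, Manthe and Parys~\cite{BCMP26}, which is the closest to
ours. They reduce it to a conjecture on finite-memory strategies in games that
combine Muller and Borel conditions. The game in Section~\ref{sec:game} is of
this kind, and it needs infinite memory. They also report an announcement by
D\v{z}amonja of a proof of both conjectures, which they could not confirm;
Theorem~\ref{thm:borel} contradicts it in the case of the tree.

The idea of interpreting a forcing extension in a monadic theory is due to
Gurevich and Shelah. With unrestricted set quantifiers, the theory of the line
encodes third-order arithmetic of the Cohen extension~\cite{GS84,She88}.
Theorem~\ref{thm:borel} is a Borel counterpart of that result. Coding numbers
by lengths of intervals, which are compared only asymptotically, comes from the
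work on \textsc{mso+u} and its variants~\cite{BPT16,BDG20}.

\paragraph*{Plan.}
Part II constructs the formula from the running example. A game forces one of
the players to count exactly (Section~\ref{sec:game}), and Borel determinacy
allows \mso to speak about this game (Section~\ref{sec:hiding}). Part III uses
the formula to do arithmetic along a generic branch, which gives
Theorem~\ref{thm:borel}. For Boolean combinations of $F_\sigma$ sets, a limit
argument then removes the forcing and gives Theorem~\ref{thm:bc}.

\section{Trees and blocks}\label{sec:prelim}

Throughout, ``almost all'' means ``all but finitely many''.

\paragraph*{Two semantics.}
The structure $2^{\le\omega}$ is equipped with the prefix and lexicographic
orders. First-order variables range over finite and infinite sequences. In the
\emph{Borel semantics}, set variables range over the sets whose intersection
with $2^\omega$ is Borel. In the \emph{\bc semantics}, this intersection must
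be a finite Boolean combination of $F_\sigma$ sets. Both semantics allow all
sets of finite sequences.

\begin{fact}\label{fact:upper}
Under either semantics, the theory of $2^{\le\omega}$ is many-one reducible to
second-order arithmetic. If there is a many-one reduction in the other
direction, then the two are computably isomorphic.
\end{fact}
\begin{proof}
Replace sets by their codes. For Borel sets, being a code and belonging to a
coded set are $\Pi^1_1$ properties. For the \bc semantics, a code is a Boolean
expression together with finitely many sets of nodes, as in
Example~\ref{ex:gdelta}. Sentences can be padded, so reductions between these
theories can be made injective, and Myhill's isomorphism theorem applies.
\end{proof}

\paragraph*{Countable branching.}
The map $n_1n_2\cdots\mapsto 1^{n_1}0\,1^{n_2}0\cdots$ embeds
$\omega^{\le\omega}$ into $2^{\le\omega}$. Its image, the prefix order and the
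left-to-right order on siblings are definable. On infinite sequences it is a
homeomorphism onto its image. Hence the Borel subsets of $\omega^\omega$ are
exactly the preimages of Borel sets, and likewise for Boolean combinations of
$F_\sigma$ sets. We may therefore write our formulas over $\omega^{\le\omega}$.
From now on, a \emph{node} is an element of $\omega^*$ and a \emph{branch} is
an element of $\omega^\omega$.

\paragraph*{Laver trees.}
A \emph{Laver tree} is a prefix-closed set of nodes $p$ with a node $s\in p$,
its \emph{stem}, such that all nodes of $p$ are comparable with $s$, and all
nodes of $p$ that extend $s$ have infinitely many children in $p$. The latter
nodes, including $s$ itself, are called \emph{branching}. The letters $p,q,r$
always denote Laver trees. We write $[p]$ for the set of branches of $p$. For
$u\in p$, we write $p_u$ for the set of nodes of $p$ comparable with $u$.
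All these notions are definable in \mso.

\paragraph*{Blocks.}
Let $A\subseteq\omega$. Those maximal intervals of $A$ which are finite are
called its \emph{blocks}. The length of a block is its number of elements.
Define
\[
 \rec(A)=\{k\ge1 : A \text{ has infinitely many blocks of length } k\}.
\]
We say that $A$ is
\begin{itemize}
\item \emph{bounded}, if the lengths of its blocks are bounded;
\item \emph{constant with value $k$}, if it has infinitely many blocks and
  almost all of them have length $k$;
\item \emph{split at $k$}, if it has infinitely many blocks of length $k$ and
  infinitely many longer ones;
\item \emph{tame}, if it is not split at any $k$.
\end{itemize}
By looking at the least element of $\rec(A)$, one sees that $A$ is tame exactly
when it has finitely many blocks, or it is constant, or the lengths of its
blocks tend to infinity.

The \emph{trace} of a set of nodes $X$ on a branch $b$ is
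\[
 X[b]=\{n\in\omega : \text{the prefix of $b$ of length $n$ is in } X\}.
\]

\part{Measuring Blocks}
This part shows how a quantifier over sets of branches can compare the lengths
of blocks. Section~\ref{sec:game} analyses a game, and Section~\ref{sec:hiding}
turns the game into a formula. No forcing is used here.

\section{The stopwatch game}\label{sec:game}

The following theorem is all that Part III needs from Part II.

\begin{theorem}[Stopwatch Theorem]\label{thm:stopwatch}
There is an \mso formula $\win(p,X)$ with the following properties, for every
Laver tree $p$ and set of nodes $X$.
\begin{enumerate}
\item[(a)] If $X[b]$ is tame for all $b\in[p]$, then the formula is true in the
  Borel semantics. If, in addition, one number bounds the lengths of all blocks
  in all of these traces, then it is also true in the \bc semantics.
\item[(b)] If there is some $k$ such that $X[b]$ is split at $k$ for all
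  $b\in[p]$, then the formula is false in both semantics.
\item[(c)] Suppose that for every $K$ there is a branching node $u$ such that
  for all $b\in[p_u]$, the trace $X[b]$ has infinitely many blocks longer than
  $K$. Then the formula is false in the \bc semantics.
\end{enumerate}
\end{theorem}

The formula describes a game between Eve and Adam. Eve is meant to keep a
number in her head, and to ring a bell after that many steps of each block. No
rule can ask for this directly, since the rules cannot count. She will be
forced to do it anyway, because the rules mention a set of branches $C$, and
two plays along the same branch must agree on whether that branch is in $C$.

\subsection{The rules}

Fix a Laver tree $p$, a set of nodes $X$ and a set of branches $C$.

\paragraph*{Arenas.}
For every branching node, group its children in $p$ into consecutive
\emph{triples}, from left to right. The three members of a triple are called
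its \emph{pass}, \emph{probe} and \emph{cut} child. The game starts in a
branching node $u$, and it is played on one of two kinds of arena. The
\emph{whole arena at $u$} consists of all nodes of $p$ that extend $u$. A
\emph{skeleton at $u$} is obtained by starting in $u$ and keeping exactly one
triple of children of every node reached.

\paragraph*{Rounds.}
A round in node $v$ goes as follows. First, Eve decides whether to \emph{ring}.
Next, Adam decides whether to \emph{promote}, and he picks a child of $v$ in
the arena, where the next round will be played. The visited nodes form a branch
$b$. Rings and promotions are not recorded in this branch.

If $v\in X$ and Adam picks a probe child or a cut child, then the round is
called a \emph{probe} or a \emph{cut}, respectively. For $v\in X$, consider the
rounds since the last visit to a node outside $X$ (or since the start, if there
was no such visit), up to and including the round in $v$. We say that at $v$,
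Eve is
\begin{itemize}
\item \emph{late}, if she rings in none of these rounds;
\item \emph{punctual}, if her first ring in these rounds is in $v$;
\item \emph{early}, if her first ring in these rounds is before $v$.
\end{itemize}

\paragraph*{The winning condition.}
A play is \emph{settled} if it has finitely many promotions. Eve wins a play
with branch $b$ if all of the following hold.
\begin{enumerate}
\item[(W1)] If the play is settled, then she is late at only finitely many cuts.
\item[(W2)] If the play is settled, she is early at almost all cuts, and she is
  punctual at infinitely many probes, then $b\in C$.
\item[(W3)] If the play is not settled and she is late at only finitely many
  probes, then $b\notin C$.
\item[(W4)] If the play is settled and she is punctual at the last node of
  infinitely many blocks of $X[b]$, then she is punctual at the last node of
  almost all blocks.
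\end{enumerate}

In the analysis, though not in the rules, we use the \emph{time} of a node
$v\in X$. This is the largest $j$ such that $v$ and its $j-1$ nearest ancestors
all belong to $X$. The nodes of a block of length $k$ have times $1,\ldots,k$.

\subsection{A strategy with a counter}

Which nodes of a branch are probes or cuts, and at what times, depends only on
the branch. Define $C_0$ to be the set of those $b\in[p]$ for which there is
some $m\ge1$ such that
\begin{equation}\label{eq:c0}
\begin{array}{l}
 \text{$b$ has infinitely many probes at time $m$,}\\
 \text{and finitely many cuts at times $\le m$.}
\end{array}
\end{equation}
This is a parity condition with infinitely many priorities, of the kind studied
in~\cite{GW06}. For fixed $m$, condition~\eqref{eq:c0} is the intersection of a
$G_\delta$ set with an $F_\sigma$ set, so $C_0$ is Borel. If all blocks on all
branches of $p$ have length at most $K$, then only $m\le K$ can
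satisfy~\eqref{eq:c0}. In that case $C_0$ is a Boolean combination of
$F_\sigma$ sets.

\begin{lemma}\label{lem:counter}
If $X[b]$ is tame for all $b\in[p]$ and $C=C_0$, then Eve wins on the whole
arena at every branching node.
\end{lemma}
\begin{proof}
Eve keeps a counter $c$, initially $1$. She rings in the nodes of $X$ whose
time is at least $c$. After each round, she adds one to $c$ if Adam has
promoted, and she subtracts one if the round was a cut at which she was late.
Being late at time $j$ implies $c>j$, so the counter stays positive.

Consider a settled play. There are finitely many increments, hence finitely
many decrements, which gives (W1). The counter has a final value $m$. If the
play eventually stays inside $X$, then the premises of (W2) and (W4) fail.
Otherwise, from some point on, Eve is late, punctual or early according to
whether the time is less than, equal to, or greater than $m$. The premise of
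(W2) then implies~\eqref{eq:c0}. The premise of (W4) implies
$m\in\rec(X[b])$, and so the tame set $X[b]$ is constant with value $m$, as
required.

For (W3), consider a play which is not settled and whose branch
satisfies~\eqref{eq:c0} for some $m$. From some point on, all cuts have times
greater than $m$, and therefore a decrement can happen only when $c>m+1$. The
promotions will thus bring the counter above $m$, where it remains. Hence Eve
is late at almost all of the infinitely many probes at time $m$.
\end{proof}

\subsection{Every winning strategy counts}

We now prove a converse, in which $C$ is arbitrary. Fix a skeleton in which
every branch leaves $X$ infinitely often, and fix a winning strategy of Eve on
it. Paths go downwards in this skeleton.

A \emph{history} is a finite sequence of rounds from the start of the game
which agrees with the strategy. It \emph{ends} in the node where the next round
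is to be played. A history that ends in $u$ can be extended along any path from
$u$, by letting Eve use her strategy and letting Adam never promote. We call
this the \emph{idle extension}. The probes and cuts of a path from $u$ to $w$
are those played before $w$. It still makes sense to ask if the idle extension
is late, punctual or early at $w$, because Eve moves first in each round.

For $i\ge0$, call a path \emph{$i$-quiet} if it has no cuts at times $\le i$
and no probes at times $<i$. Such paths are closed under concatenation, and
they are also $j$-quiet for $j\le i$. For $i\ge 1$, a history is
\emph{calibrated to $i$} if it ends in a node $u\notin X$, and for every
$i$-quiet path from $u$ to a node $w$ of time $i$, its idle extension is
punctual at $w$. This property is preserved by idle extension along an
$i$-quiet path that ends outside $X$.

\begin{lemma}[Calibration Lemma]\label{lem:calibration}
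For every $k$ there are histories $x_1,\ldots,x_k$, all ending in the same
node, such that $x_i$ is calibrated to $i$.
\end{lemma}
\begin{proof}
By \emph{leaving $X$} we mean taking pass children, without promotions, until
the current node is outside $X$. This terminates by the assumption on the
skeleton.

The proof is by induction. Suppose that $x_1,\ldots,x_i$ have been found and
end in $u\notin X$. For $i=0$, let $u$ be any node of the skeleton outside $X$.
It suffices to find a history $y$, calibrated to $i+1$, whose end is reached
from $u$ by an $i$-quiet path, since $x_1,\ldots,x_i$ can then be extended idly
along that path.

Define a \emph{candidate} to be a history whose end is outside $X$ and is
reached from $u$ by an $i$-quiet path. A path from the end of a candidate $y$
is \emph{safe for $y$} if it is $i$-quiet and the idle extension of $y$ is not
late at any of its probes.

\paragraph*{Not too soon.}
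We claim that some candidate $y$ has the following property.
\begin{enumerate}
\item[(A)] If a path safe for $y$ ends in a node of time $i$, then the idle
  extension of $y$ is late at that node.
\end{enumerate}
For $i=0$ this is vacuous. Let $i\ge1$, and suppose that no candidate
satisfies~(A). Start with $y=x_i$ and repeat the following two steps forever.
\begin{enumerate}
\item Extend $y$ by one round with a promotion and a pass child, and then leave
  $X$. The result is a candidate, so it violates (A).
\item Extend $y$ idly along a safe path to a node of time $i$ at which it is
  not late. Probe in that node, without promoting, and then leave $X$.
\end{enumerate}
In the limit we get a play, whose branch $b$ is $i$-quiet from $u$ on. This play
is not settled, and after $u$ Eve is never late at a probe. By (W3), we have
$b\notin C$.

Now consider the idle extension of $x_i$ along the same branch $b$. It is
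settled. By calibration, it is punctual at every node of time $i$ after $u$.
In particular, it is punctual at the probes added in step 2. Every cut after
$u$ has time greater than $i$, so this play is early there. By (W2), we have
$b\in C$. This contradiction proves the claim.

\paragraph*{Not too late.}
Property (A) is preserved when $y$ is extended idly along a safe path that ends
outside $X$. We claim that some extension of this kind also has the following
property.
\begin{enumerate}
\item[(B)] If a path safe for $y$ ends in a node of time $i+1$, then the idle
  extension of $y$ is not late at that node.
\end{enumerate}
Otherwise we could repeat the following forever, without promotions: follow a
safe path to a node of time $i+1$ where Eve is late, cut in that node, and
leave $X$. Each repetition is a safe path, because an $i$-quiet path may cut at
time $i+1$. The limit is a settled play in which Eve is late at infinitely many
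cuts, contradicting (W1).

\paragraph*{Conclusion.}
Let $y$ satisfy (A) and (B), and consider an $(i+1)$-quiet path from its end.
This path is safe for $y$. If not, let $w$ be its first probe at which the idle
extension is late. The path up to $w$ is safe, and $w$ has time at least $i+1$.
So the stretch of $X$ that leads to $w$ contains a node of time $i+1$, and Eve
is late at that node too. This contradicts (B).

If the path ends in a node of time $i+1$, then by (B) Eve is not late at that
node. If $i\ge1$, then by (A) she is late at its parent. Hence she is punctual,
and $y$ is calibrated to $i+1$.
\end{proof}

\section{Hiding moves from a set of branches}\label{sec:hiding}

The Calibration Lemma compares different plays along one branch. This is an
obstacle to describing the game in \mso. In the usual description, as in the
formula for determinacy from~\cite{BCMP26}, a strategy is a subtree and every
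move is a step in the tree. The set $C$ could then see the rings and the
promotions. Our solution is to describe only strategies of Adam, and to let him
choose which child stands for which answer of Eve. With infinitely many
children to choose from, Eve cannot use the branch to communicate with $C$.

\paragraph*{Refutations.}
Fix $p$, $X$ and $C$. A \emph{refutation at} a branching node $u$ is a subtree
of the whole arena at $u$, with root $u$, in which every node has exactly two
children. One of these is labelled ``ring'' and the other ``no ring'', and each
of them is additionally labelled ``promotion'' or ``no promotion''. A branch of
this subtree describes a play, with the labels of a node giving the decisions
made in the round at its parent. We require that Eve loses all of these plays.

A refutation is given by finitely many sets of nodes. Pass, probe and cut
children are definable by counting siblings in $p$ modulo three, and
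(W1)--(W4) are \mso properties of a labelled branch. Therefore the following is
an \mso formula:
\[
 \win(p,X) \quad=\quad
 \exists C\ \text{``there is no refutation at any branching node of $p$''}.
\]

\begin{lemma}[Hiding Lemma]\label{lem:hiding}
Let $C$ be Borel and let $u$ be a branching node.
\begin{enumerate}
\item If Eve wins on the whole arena at $u$, then there is no refutation at $u$.
\item If there is no refutation at $u$, then Eve wins on some skeleton at $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, follow Eve's winning strategy down a supposed refutation.
This gives a play that she both wins and loses.

For the second item, consider an auxiliary game that starts in $u$. In a node
$v$, Adam makes an \emph{offer}. It consists of two distinct children $v_0,v_1$
of $v$ in $p$, and two bits $a_0,a_1$. Eve answers with a bit $e$, and the game
moves to $v_e$. This is read as a round of the stopwatch game in which Eve
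rings if $e=1$ and Adam promotes if $a_e=1$. The winner is given by
(W1)--(W4).

Since $v_0\ne v_1$, a node is reached by at most one finite play consistent
with a given strategy of Adam. Therefore a winning strategy of Adam would give
a refutation. The auxiliary game has countably many moves and a Borel winning
condition, so it is determined~\cite{Mar75}. Hence Eve has a winning strategy
$\tau$ in it.

Let $h$ be a finite auxiliary play which is consistent with $\tau$ and ends in
$v$. Call a triple of children of $v$ \emph{$e$-good for $h$} if for every node
$v'$ of the triple and every bit $a$, there is an offer with
$(v_e,a_e)=(v',a)$ that $\tau$ answers with $e$ after $h$. Call the triple
\emph{bad for $h$} if it is neither $0$-good nor $1$-good.

At most one triple is bad for $h$. Indeed, suppose that there are two. Take a
pair $(v_0,a_0)$ which shows that the first is not $0$-good, and a pair
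$(v_1,a_1)$ which shows that the second is not $1$-good. Together they form a
legal offer, which $\tau$ can answer with neither $0$ nor $1$.

We build the skeleton and Eve's strategy on it by induction on depth. To every
skeleton node $v$ at distance $n$ from $u$, and every sequence
$\alpha\in\{0,1\}^n$ of decisions about promotions, we assign a finite
auxiliary play $h(v,\alpha)$ which is consistent with $\tau$ and ends in $v$.
For $v=u$ this is the empty play. Given the $2^n$ plays assigned to $v$, choose
a triple of children of $v$ that is bad for none of them, and put it into the
skeleton. In node $v$, after the decisions $\alpha$, Eve plays a bit $e$ such
that the triple is $e$-good for $h(v,\alpha)$. For $v'$ in the triple and
$a\in\{0,1\}$, define $h(v',\alpha a)$ by extending $h(v,\alpha)$ with an offer
from the definition of $e$-goodness, and with the answer $e$.

Every play consistent with this strategy has the same nodes, rings and
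promotions as some auxiliary play consistent with $\tau$. So Eve wins it.
\end{proof}

\begin{proof}[Proof of the Stopwatch Theorem]
For (a), take $C=C_0$, and use Lemma~\ref{lem:counter} and the first item of
the Hiding Lemma.

For (b), suppose that the formula is true. In both semantics the witness $C$ is
Borel, so Eve wins on some skeleton. Every branch has infinitely many blocks,
so the Calibration Lemma gives a history calibrated to $k$. Extend it idly
along pass children forever. From then on, Eve is punctual at the last node of
every block of length $k$, and early at the last node of every longer block.
This contradicts (W4).

For (c), suppose that the formula is witnessed by a Boolean combination $C$ of
finitely many $G_\delta$ sets. Describe each of these by a set of nodes, as in
Example~\ref{ex:gdelta}. Represent a round by a letter which records the ring,
the promotion, the kind of child, and whether the current node belongs to $X$
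and to each of these sets. The winning condition is an $\omega$-regular
language over this finite alphabet. Let $K$ be the number of states in a
deterministic parity automaton for it.

Choose $u$ for this $K$, as in the assumption of (c). By the Hiding Lemma, Eve
wins on some skeleton at $u$. Parity games are positionally determined,
see~\cite{Zie98}, so she has a winning strategy there which depends only on the
current node and the current state of the automaton. Apply the Calibration
Lemma to this strategy, obtaining $x_1,\ldots,x_{K+1}$. Two of these histories
lead to the same state, so their idle extensions along pass children ring in
the same nodes. But this branch goes on to visit a block longer than $K$, in
which the extension of $x_i$ first rings at time $i$. This is a contradiction.
\end{proof}

\begin{running}
The claims made in the introduction follow from the theorem, with
$p=\omega^*$. Consider again the block lengths $1,2,3,\ldots$, and take any
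skeleton with $C=C_0$. Eve wins, by the strategy from Lemma~\ref{lem:counter}.
By the Calibration Lemma, each of her winning strategies has arbitrarily many
histories that end in one node and behave differently afterwards. So none of
these strategies has finite memory, even if the memory updates can see the
current node. Coding each round by a fixed number of binary steps, with rings
and promotions kept in the state, gives a Muller--Borel game that violates the
conjecture of~\cite{BCMP26}.
\end{running}

\part{Arithmetic}
This part derives the main theorems from the Stopwatch Theorem. Arithmetic is
first interpreted in a single $\omega$-word (Section~\ref{sec:word}), then
along a generic branch (Sections~\ref{sec:generic} and~\ref{sec:borel}), and
finally in a limit of subtrees (Section~\ref{sec:bc}).

\section{Arithmetic in one word}\label{sec:word}

It is convenient to do arithmetic on the positive integers, with only the
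atomic formulas $x+y=z$ and $x\in Z$. It is well known that nothing is lost.
Equality, order and $1$ are definable. A number $x$ divides $y$ if $y$ is in
every set that contains $x$ and is closed under adding $x$. The least common
multiple of $x$ and $x+1$ is $x^2+x$, which defines squaring, and
$(x+y)^2=x^2+y^2+2xy$ then defines multiplication.

For a property $P$ of subsets of $\omega$, we write \mso{}$+P$ for \mso over
$(\omega,<)$ extended with atomic formulas $P(A)$.

\begin{lemma}\label{lem:word}
Let $P$ be either ``tame'' or ``tame and bounded''. Code a number by any
constant set with that value, and code a set of numbers $Z$ by any $A$ with
$\rec(A)=Z$. Every number and every set of numbers has a code. Being constant,
and the relations $x\in Z$ and $x+y=z$ on codes, are definable in \mso{}$+P$.
\end{lemma}
\begin{proof}
Codes clearly exist. If $P$ is ``tame and bounded'', then $A$ is constant if
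and only if it has infinitely many blocks and satisfies $P$. Suppose that $P$
is ``tame''. Let $A^-$ be obtained from $A$ by removing the last element of
every second block. If $A$ is constant with value $k\ge2$, then $A^-$ is split
at $k-1$. If $A$ is tame but not constant, then $A^-$ is tame. So $A$ is
constant if and only if either it is constant with value $1$, which plain \mso
can say, or $A$ is tame and $A^-$ is not.

Let $N$ be constant. Its value is in $\rec(A)$ if and only if some constant set
$B$ shares infinitely many blocks with $N$ and infinitely many blocks with $A$.
To construct $B$, alternately pick blocks of the right length from $N$ and from
$A$, far apart from each other. The converse is immediate. When $A$ is constant
too, this formula defines equality of values.

Finally, the values of constant sets $N_1,N_2$ add up to the value of a
constant set $N_3$ if and only if there are constant sets $B_1,B_2,B_3$, with
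the same respective values, such that infinitely many blocks of $B_3$ are
disjoint unions of a block of $B_1$ and a block of $B_2$.
\end{proof}

\section{The generic branch}\label{sec:generic}

The Stopwatch Theorem applies when all branches of a Laver tree behave alike.
Forcing is a systematic way of passing to such trees.

\paragraph*{Laver forcing.}
The conditions of Laver forcing~\cite{Lav76} are the Laver trees, with subtrees
being stronger. We write $g$ for the generic branch, which is a branch of every
tree in the generic filter. The conditions below any given one form a copy of
the whole order. Hence a sentence without parameters is forced by all
conditions or by none, and in the first case we call it \emph{true after adding
a Laver real}. We use three standard facts, for which see~\cite{Lav76} and
\cite[Chapters 25, 28 and 31]{Jec03}.
\begin{enumerate}
\item[(F1)] For every $p$ and every statement of the forcing language, some
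  $q\subseteq p$ with the same stem as $p$ forces the statement or its negation.
\item[(F2)] If $B$ is Borel and $[p]\subseteq B$, then $p\Vdash g\in B$, where
  $B$ is reinterpreted from its code. This is $\Pi^1_1$ absoluteness.
\item[(F3)] Laver forcing preserves $\omega_1$.
\end{enumerate}
The next two lemmas are also known; for the game in the first one,
see~\cite{GRSS95}. We include the short proofs.

\begin{lemma}\label{lem:dichotomy}
For every $p$ and every Borel set $B$, some $q\subseteq p$ with the same stem
satisfies $[q]\subseteq B$ or $[q]\cap B=\emptyset$. Under projective
determinacy, this also holds for projective $B$.
\end{lemma}
\begin{proof}
Two players start in the stem. In each round, player I forbids finitely many
children of the current node, and player II moves to some other child in $p$.
Player II wins if the resulting branch is in $B$. The game is determined. Fix a
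winning strategy of either player. After any finite play consistent with it,
infinitely many children can be reached in one more round. Choose one such
round for each of these children, and iterate. The nodes obtained, together
with the prefixes of the stem, form the required tree.
\end{proof}

By (F2), if $p\Vdash g\in B$ for a Borel set $B$, then the tree from the lemma
satisfies $[q]\subseteq B$. We call this \emph{shrinking $p$ into $B$}.

The next lemma is the reason for using Laver forcing. It says that every subset
of $\omega$ in the extension is the trace of a set of nodes from the ground
model.

\begin{lemma}\label{lem:reading}
For every $p$ and every name $\dot A$ for a subset of $\omega$, there are
$q\subseteq p$ and a set of nodes $X$ such that $q\Vdash\dot A=X[g]$.
\end{lemma}
\begin{proof}
Let the stem have length $\ell$. By (F1), there is $p^\ell\subseteq p$ with the
same stem which decides $n\in\dot A$ for all $n\le\ell$. Given $p^n$, consider
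each of its nodes $u$ of length $n+1$, and replace $(p^n)_u$ by a subtree with
stem $u$ which decides $n+1\in\dot A$. Call the result $p^{n+1}$. This step
does not remove any nodes of length at most $n+1$, so $q=\bigcap_n p^n$ is a
Laver tree. For each $u\in q$, the tree $q_u$ decides $|u|\in\dot A$. Put $u$
into $X$ if the decision is positive.
\end{proof}

\begin{lemma}\label{lem:forcing}
Let $P$ be ``tame'' in the case of the Borel semantics, and ``tame and
bounded'' in the case of the \bc semantics. From a formula
$\psi(A_1,\ldots,A_n)$ of \mso{}$+P$ one can compute an \mso formula, with free
variables $p,X_1,\ldots,X_n$, which in the respective semantics expresses
\[
 p\Vdash\psi(X_1[g],\ldots,X_n[g]).
\]
\end{lemma}
\begin{proof}
As usual, we may assume that $\psi$ has only set variables, and that it is
built using $\neg,\wedge,\exists$ from $P(A)$, from $A\subseteq B$, and from
``every element of $A$ is smaller than every element of $B$''. The last two are
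Borel properties. By (F2) and shrinking, $p$ forces one of them if and only if
every $q\subseteq p$ contains some $r$ on all of whose branches it holds. This
can be said in \mso.

For the remaining atomic formula, we claim that
\begin{equation}\label{eq:atom}
 p\Vdash P(X[g]) \qquad\text{iff}\qquad
 \forall q\subseteq p\ \ \exists r\subseteq q\ \ \win(r,X).
\end{equation}
Assume the left side and let $q\subseteq p$. In the \bc case, first strengthen
$q$ so that it forces a specific bound on the lengths of blocks. Now shrink it
to a tree $r$ on all of whose branches the trace of $X$ is tame and, in the \bc
case, obeys this bound. Item (a) of the Stopwatch Theorem gives $\win(r,X)$.

Assume that the left side fails. Then some $q\subseteq p$ forces that $X[g]$ is
split at a specific $k$ or, in the \bc case only, some $q\subseteq p$ forces
that $X[g]$ is unbounded. Shrink $q$ so that all of its branches have the
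forced property. Then $\win(r,X)$ fails for every $r\subseteq q$, by item (b)
or item (c), respectively. This proves~\eqref{eq:atom}.

Conjunction is immediate, and $p$ forces $\neg\psi$ if and only if no
$q\subseteq p$ forces $\psi$. Finally, by Lemma~\ref{lem:reading},
\[
 p\Vdash\exists A\ \psi(A) \qquad\text{iff}\qquad
 \forall q\subseteq p\ \ \exists r\subseteq q\ \ \exists X\ \ r\Vdash\psi(X[g]).
\]
The new quantifiers all range over sets of nodes.
\end{proof}

\begin{running}
The translation in Lemma~\ref{lem:forcing} is the same for both semantics; only
the meaning of $P$ changes. Consider the sentence ``some $A$ has infinitely
many blocks, almost all of length at least two, and satisfies both $P(A)$ and
$P(A^-)$''. For ``tame'' it is true, as shown by the lengths $1,2,3,\ldots$ For
``tame and bounded'' it is false. Its translation, with $p=\omega^*$, is
therefore a sentence on which the Borel and \bc semantics disagree.
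\end{running}

\section{Borel sets}\label{sec:borel}

We can now prove Theorem~\ref{thm:borel}. Given a sentence $\varphi$ of
arithmetic, translate it into \mso{}$+P$ using Lemma~\ref{lem:word}. That lemma
is a theorem of \textsc{zfc}, so the translation is also correct in the Laver
extension. Then apply Lemma~\ref{lem:forcing} with $p=\omega^*$. The resulting
sentence is true in the Borel semantics if and only if $\varphi$ is true after
adding a Laver real. It remains to prove the three consequences.

\paragraph*{Hardness.}
By Shoenfield's absoluteness theorem \cite[Chapter 25]{Jec03}, forcing does not
change the truth of $\Sigma^1_2$ and $\Pi^1_2$ sentences. This gives item 1.

\paragraph*{If every real is constructible.}
The set of constructible reals has a $\Sigma^1_2$ definition
\cite[Chapter 25]{Jec03}, and it is not changed by forcing. So $\varphi$ is
true if and only if its relativisation to constructible sets is true after
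adding a Laver real. By Fact~\ref{fact:upper}, this gives the first half of
item 2.

\paragraph*{If projective determinacy holds.}
In this case a sentence of arithmetic is true if and only if it is true after
adding a Laver real, which gives the second half of item 2. For completeness,
here is the usual argument. Let $\varphi$ be a string of set quantifiers
followed by an arithmetical formula, where sets are now taken literally and not
as codes. We show by induction that for every tuple $\bar X$ of sets of nodes,
\[
 \varphi(\bar X[b]) \text{ for all } b\in[p]
 \qquad\text{implies}\qquad p\Vdash\varphi(\bar X[g]).
\]
The base case is (F2). For a universal quantifier, use Lemma~\ref{lem:reading}
to replace an arbitrary name by a trace, below an arbitrary $q\subseteq p$, and
apply the induction hypothesis.

Suppose that $\varphi$ is $\exists Z\,\psi$. By projective uniformisation,
which follows from projective determinacy \cite[Section 39]{Kec95}, some
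projective function $f$ satisfies $\psi(\bar X[b],f(b))$ for all $b\in[p]$. Let
$q\subseteq p$. Repeat the proof of Lemma~\ref{lem:reading} below $q$, using
Lemma~\ref{lem:dichotomy} for the sets $\{b: n\in f(b)\}$ in place of (F1).
This gives $r\subseteq q$ and $Y$ with $f(b)=Y[b]$ for all $b\in[r]$. By the
induction hypothesis, $r$ forces $\psi(\bar X[g],Y[g])$. Since $q$ was
arbitrary, $p$ forces $\varphi(\bar X[g])$.

So every true sentence is forced. Applying this to negations gives the converse.

\paragraph*{Independence.}
Let $\varphi$ say that there are uncountably many constructible reals. By (F3),
it is true after adding a Laver real to $L$. If we first force over $L$ to make
$\omega_1^L$ countable, then $\varphi$ is false in all further extensions. The
translation of $\varphi$ is the sentence required by item 3. \qed

\section{Boolean combinations of $F_\sigma$ sets}\label{sec:bc}

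In this section we use the \bc semantics and prove Theorem~\ref{thm:bc}. The
aim is to speak about the sets of the ground model, and not those of the
extension. We do this by taking limits along the children of the root. For sets
of numbers, a limit can always be found by compactness. Numbers, however, can
escape to infinity. The \bc semantics is able to prevent this, because a single
Boolean combination has to serve all children at once.

\paragraph*{Representing numbers and sets.}
Call a Laver tree \emph{stemless} if its stem is the root. Let $p$ be stemless,
and let $X$ be a set of nodes.
\begin{itemize}
\item $X$ \emph{represents the number $n$ on $p$} if $p$ forces that $X[g]$ is
  constant with value $n$.
\item $X$ \emph{represents the set $Z$ on $p$} if for every $k\ge1$, almost all
  children $u$ of the root in $p$ have the following property: $p_u$ forces
  $k\in\rec(X[g])$ if $k\in Z$, and forces $k\notin\rec(X[g])$ otherwise.
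\end{itemize}
Here $Z$ is a set from the ground model. Both notions are inherited by stemless
subtrees of $p$. Let $\num(p,X)$ be the \mso formula which says that $X[b]$ has
infinitely many blocks for every $b\in[p]$, and that $\win(q,X)$ holds for every
Laver tree $q\subseteq p$.

\begin{lemma}\label{lem:represent}
Let $p$ be stemless.
\begin{enumerate}
\item Every set of positive integers is represented on $p$. Every positive
  integer is represented on $p$ by some $X$ that satisfies $\num(p,X)$.
\item Every $X$ represents some set on some stemless $q\subseteq p$.
\item If $\num(p,X)$ holds, then $X$ represents some number on some stemless
  $q\subseteq p$.
\end{enumerate}
\end{lemma}
\begin{proof}
For item 1, let $X$ be the set of nodes whose depth is in a suitable
$A\subseteq\omega$, as in the running example. To represent a set $Z$, choose
$A$ with $\rec(A)=Z$. To represent a number $n$, let $A$ consist of the numbers
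not divisible by $n+1$. Then $\num(p,X)$ holds by item (a) of the Stopwatch
Theorem.

For item 2, use (F1) to find stemless trees
$p\supseteq p^1\supseteq p^2\supseteq\cdots$ such that $p^k$ decides
$k\in\rec(X[g])$. Let $Z$ be the set of those $k$ for which the decision is
positive. Choose pairwise distinct children of the root $u_k\in p^k$, and let
$q=\bigcup_k (p^k)_{u_k}$. For $j\ge k$ we have $q_{u_j}\subseteq p^k$, and
therefore $X$ represents $Z$ on $q$.

For item 3, observe that by~\eqref{eq:atom} and (F2), the tree $p$ forces that
$X[g]$ is tame, bounded, and has infinitely many blocks. Hence it forces that
$X[g]$ is constant. Suppose that no stemless subtree of $p$ forces a specific
value. Then for every $K$, applying (F1) $K$ times gives a stemless
$p^K\subseteq p$ which forces the value to be greater than $K$. Choose pairwise
distinct children of the root $u_K\in p^K$. Shrink $(p^K)_{u_K}$, keeping its
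stem, to a tree $q^K$ such that on each of its branches $X$ has infinitely many
blocks longer than $K$. The union $q=\bigcup_K q^K$ is a Laver tree inside $p$,
and it satisfies the assumption of item (c) in the Stopwatch Theorem. So
$\win(q,X)$ is false, which contradicts $\num(p,X)$.
\end{proof}

\paragraph*{The translation.}
To a formula $\varphi$ of arithmetic we assign an \mso formula
$\varphi^\#(p,\bar X)$. Here $p$ is a stemless tree, and $\bar X$ has one set
of nodes for each free variable of $\varphi$.

If $\varphi$ is atomic, then $\varphi^\#$ says that for almost all children $u$
of the root in $p$, the tree $p_u$ forces that the codes $\bar X[g]$ satisfy
$\varphi$. This can be said in \mso by Lemmas~\ref{lem:word}
and~\ref{lem:forcing}. The translation commutes with $\neg$ and $\wedge$. For
quantifiers, with $q$ ranging over the stemless subtrees of $p$, define
\begin{align*}
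 (\exists Z\,\psi)^\#(p,\bar X) &\ =\ \exists Y\ \forall q\ \ \psi^\#(q,\bar X,Y),\\
 (\exists x\,\psi)^\#(p,\bar X) &\ =\ \exists Y\ \big(\num(p,Y)\wedge
     \forall q\ \ \psi^\#(q,\bar X,Y)\big).
\end{align*}

\begin{lemma}\label{lem:truth}
If $\bar X$ represents a tuple $\bar a$ of numbers and sets on a stemless tree
$p$, then $\varphi^\#(p,\bar X)$ holds if and only if $\varphi(\bar a)$ is true.
\end{lemma}
\begin{proof}
We use induction on $\varphi$. Let $\varphi$ be atomic. By the definition of
representation, almost all trees $p_u$ force $\varphi$ if $\varphi(\bar a)$ is
true, and almost all of them force its negation otherwise. Since the root has
infinitely many children, the claim follows. The Boolean connectives are
immediate.

Consider an existential quantifier. If it has a witness, represent this witness
on $p$ by some $Y$, using item 1 of Lemma~\ref{lem:represent}. All
representations are inherited by every stemless $q\subseteq p$, so the
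induction hypothesis gives $\psi^\#(q,\bar X,Y)$ for all such $q$.

Conversely, let $Y$ witness the translated formula. By item 2 or item 3 of
Lemma~\ref{lem:represent}, it represents an object $a'$ of the appropriate sort
on some stemless $q\subseteq p$. Since $\psi^\#(q,\bar X,Y)$ holds, the
induction hypothesis gives $\psi(\bar a,a')$.
\end{proof}

In particular, a sentence $\varphi$ is true if and only if
$\varphi^\#(\omega^*)$ is true in the \bc semantics. Together with
Fact~\ref{fact:upper}, this proves Theorem~\ref{thm:bc}. \qed

\section{Future work}

The following questions remain open.
\begin{itemize}
\item Does \textsc{zfc} prove that the Borel theory is computably isomorphic to
  second-order arithmetic? The argument of Section~\ref{sec:bc} does not apply,
  because Borel sets in countably many disjoint subtrees can always be combined
  into one Borel set.
\item Which fragments still admit finite descriptions of algebras, in the
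  spirit of~\cite{Boj15}? In the formula $\win$, the quantifier over sets of
  branches is followed by a universal quantifier over sets of nodes and an
  existential quantifier over branches. A decidable fragment will have to
  restrict this pattern.
\item Positive results on finite memory are proved in~\cite{BCMP26} for several
  classes of games. Which combinations of Muller and Borel conditions allow a
  stopwatch, and which allow finite memory?
\end{itemize}

\end{document}
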